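\documentclass{article}
\usepackage{fullpage,parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Ha}{\mathcal{H}^{\alpha}}
\newcommand{\Col}{\mathcal{C}}
\newcommand{\Row}{\mathcal{R}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\begin{document}
\title{Optimal estimation in polynomial time for random graphs with generic infinite rank kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For latent position graphs with a H\"older kernel, the estimators known to attain the minimax rate take exponential time, and low-degree lower bounds indicate that efficient estimators must be slower in the worst case. We prove that this gap is absent for typical kernels. Add to an arbitrary $\alpha$-H\"older kernel on a $d$-dimensional latent space a small random field of the same smoothness. On a graph with $n$ vertices and sparsity $\rho_n\ge n^{-1}\log n$, a polynomial-time estimator then recovers all edge probabilities simultaneously with normalized error of order
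\[
\Bigl(\frac{\log n}{n\rho_n}\Bigr)^{1/2}+\Bigl(\frac{\log n}{n^2\rho_n}\Bigr)^{\alpha/(2\alpha+2d)}.
\]
This holds for every $d$ and every non-integer $\alpha>0$, and no estimator does better. In mean squared error the method attains the minimax rate of Gao, Lu and Zhou, while on the same kernels every spectral truncation of a dense graph is polynomially slower. The upper bounds also hold on an open dense set of kernels and, up to an arbitrarily slowly diverging factor, for almost every kernel in the sense of prevalence. The main tool is a multiscale spectral embedding that needs no eigengap, eigenvalue decay or definiteness assumption.
\end{abstract}

\section{Introduction}
A basic task in statistical network analysis is to estimate the matrix $P$ of edge probabilities from one adjacency matrix $A$. In a latent position model, $P_{ij}=\rho_n\kappa(X_i,X_j)$, and neither the kernel $\kappa$ nor the positions $X_i$ are observed. If $\kappa$ is only assumed to be smooth, it typically has infinite rank.

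For dense graphs and $\alpha$-H\"older kernels on $[0,1]^2$, Gao, Lu and Zhou \cite{glz} showed that the minimax mean squared error is
\begin{equation}\label{eq:glz}
n^{-2\alpha/(\alpha+1)}+n^{-1}\log n .
\end{equation}
Their estimator searches over all partitions of the vertices. The standard efficient alternative truncates the spectrum of $A$ and has the slower rate $n^{-2\alpha/(2\alpha+1)}$ \cite{chatterjee,xu}. Tang and Cape \cite{tc} developed a row-wise theory of this truncation for infinite rank kernels. They used it to bound the entrywise error and to test whether two vertices share a position, under eigengap conditions and with a bias from the discarded eigenvalues. Whether \eqref{eq:glz} can be reached efficiently has been a prominent open question \cite{xu,wx}. Luo and Gao \cite{lg} gave evidence for a negative answer, by proving that low-degree polynomial estimators cannot reach it in the worst case.

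This paper shows that the answer is positive outside an exceptional set of kernels. We follow the smoothed analysis of Spielman and Teng \cite{st}: an adversary chooses the kernel, and it is then slightly perturbed at random. Throughout, the latent distribution has a density bounded above and below. Our results are as follows.
\begin{enumerate}
\item After the perturbation, the rate \eqref{eq:glz} is attained in polynomial time with no logarithmic loss. The result extends to all latent dimensions, to average degrees down to $\log n$, and to the maximum entrywise error (Theorem~\ref{thm:smoothed}).
\item The entrywise rate is optimal for the perturbed model. For $\alpha<1$ the mean squared error is still at least of order \eqref{eq:glz}, and spectral truncation remains slow at every rank. Thus the perturbation does not help by making the kernel statistically simpler or closer to low rank (Theorem~\ref{thm:lower}).
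\item No perturbation is needed for kernels in an open dense set, or for almost every kernel (Theorem~\ref{thm:generic}).
\item The upper bounds come from one deterministic condition and one embedding algorithm, which recovers the latent metric up to bounded distortion and a small additive error (Theorem~\ref{thm:embed}). The embedding also gives simultaneous tests for equality of latent positions with a power guarantee (Corollary~\ref{cor:test}).
\end{enumerate}

The difficult case is $\alpha<1$. Vertices must then be located far more precisely than the leading eigenvectors of $A$ are known to allow. We proceed from coarse to fine scales. Suppose the positions are known to resolution $2R$. Averaging the columns of $A$ over cells of that size removes most of the noise dimensions. The rows within one cell have low effective rank, so a local singular value decomposition denoises them. For a generic kernel these averaged rows still distinguish vertices at distance $R$, and the step can be repeated. It continues to work down to the bandwidth that one would use if the positions were known.

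The algorithm establishes what is possible in polynomial time. Its running time has high degree, and we make no claim about its practical performance.

\subsection{Notations}
We write $[n]=\{1,\dots,n\}$, and $|x|$ for the maximum norm of a latent position. For a matrix $M$, the spectral, Frobenius and maximum entrywise norms are $\|M\|$, $\|M\|_F$ and $\|M\|_{\max}$. Its $k$-th singular value is $s_k(M)$, and $M_{S,S'}$ is a submatrix.

Fix $\nu\ge1$. An event holds \emph{with high probability} if its probability is at least $1-Cn^{-\nu}$. Unless stated otherwise, the positive constants $c,C,a$ and those hidden in $\lesssim$ and $\asymp$ depend only on $\nu$ and on the parameters $\alpha,d,L,b$ introduced below. They may change between occurrences, and $n$ is assumed to exceed such a constant.

\section{Setup}
Let $\X=[0,1]^d$, and let $F$ be a distribution on $\X$ with a density taking values in $[1/b,b]$.

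\begin{definition}[Latent position graph]
Let $\kappa:\X^2\to[0,1]$ be symmetric and let $n^{-1}\log n\le\rho_n\le1$. Draw $X_1,\dots,X_n$ independently from $F$ and set $P_{ij}=\rho_n\kappa(X_i,X_j)$. We write $A\sim\mathrm{LPG}(\kappa,F;\rho_n)$ if $A$ is symmetric and, given the positions, the $A_{ij}$ with $i\le j$ are independent Bernoulli variables with means $P_{ij}$. Put $E=A-P$.
\end{definition}

For $\alpha>0$ let $\ell=\lceil\alpha\rceil-1$. The H\"older norm $\|\cdot\|_\alpha$ is the sum of the supremum norms of all derivatives of order at most $\ell$ and the $(\alpha-\ell)$-H\"older seminorms of those of order $\ell$. Let $\Ha$ be the Banach space of symmetric functions on $\X^2$ with finite norm. For $L\ge1$, let $\Ha(L)$ consist of its $[0,1]$-valued members of norm at most $L$. Define
\[
\beta=\min\{\alpha,1\},\qquad \Delta(x,x')=|x-x'|^\beta,\qquad D=d/\beta,\qquad g_{x,x'}=\kappa(x,\cdot)-\kappa(x',\cdot),
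\]
and write $\Delta_{ij}=\Delta(X_i,X_j)$. Then $\Delta$ is a metric, and if $\|\kappa\|_\alpha\le L$,
\begin{equation}\label{eq:basic}
\|g_{x,x'}\|_\infty\le L\Delta(x,x'),\qquad F\{y:\Delta(x,y)\le r\}\asymp r^D\quad(0<r\le1).
\end{equation}
Our rates are expressed through
\begin{gather*}
\delta_n=\Bigl(\frac{\log n}{n\rho_n}\Bigr)^{1/2},\qquad h_n=\Bigl(\frac1{n^2\rho_n}\Bigr)^{1/(2\alpha+2d)},\qquad \bar h_n=\Bigl(\frac{\log n}{n^2\rho_n}\Bigr)^{1/(2\alpha+2d)},\\
\epsilon_n=\delta_n+h_n^\alpha,\qquad \bar\epsilon_n=\delta_n+\bar h_n^\alpha,\qquad r_n=\delta_n+(n^2\rho_n)^{-1/(2D+2)}.
\end{gather*}
Note that $r_n=\epsilon_n$ when $\alpha\le1$.

The perturbation is a random spline series. Let $\psi$ be the centered tensor-product cardinal B-spline of degree $\ell+2$ on $\mathbb R^d$. It is nonnegative, compactly supported and $\ell+1$ times continuously differentiable. It satisfies $\sum_{k\in\mathbb Z^d}\psi(x-k)=1$ and $\sum_{k\in\mathbb Z^d}k\,\psi(x-k)=x$. Put $\psi_{jk}(x)=\psi(2^jx-k)$.

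\begin{definition}[Random perturbation]
Let $\xi_{jkl}=\xi_{jlk}$ be uniform on $[-1,1]$ and independent apart from this symmetry. Set
\[
G_j(x,y)=2^{-j\alpha}\sum_{k,l\in\mathbb Z^d}\xi_{jkl}\psi_{jk}(x)\psi_{jl}(y),\qquad G=\sum_{j\ge0}G_j .
\]
\end{definition}

The derivatives of $G_j$ of order $m\le\ell+1$ are bounded by $C2^{j(m-\alpha)}$. Also $\sum_j2^{j(\ell-\alpha)}\min\{1,2^ju\}\lesssim u^{\alpha-\ell}$ for non-integer $\alpha$. Hence, for every realization and all $\sigma_j\ge0$,
\begin{equation}\label{eq:Gnorm}
\Bigl\|\sum_j\sigma_jG_j\Bigr\|_\alpha\lesssim\sum_j\sigma_j\quad\text{for all }\alpha,\qquad
\Bigl\|\sum_j\sigma_jG_j\Bigr\|_\alpha\lesssim\sup_j\sigma_j\quad\text{for non-integer }\alpha .
\end{equation}

We next define the property that the algorithm uses. For a continuous function $g$ on $\X$ and $h\ge0$, let
\[
[g]_h=\sup_{\varphi}\int\min_{z:\,\Delta(y,z)\le h}\{\varphi(z)g(y)\}\dd F(y),
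\]
where $\varphi$ ranges over continuous functions from $\X$ to $[-1,1]$. This is the correlation with $g$ that a bounded test function can guarantee when its argument may be misplaced by $h$. It is nonincreasing in $h$, and $[g]_0=\|g\|_{L^1(F)}$. Moreover,
\begin{equation}\label{eq:blur}
\bigl|[g]_h-[g']_h\bigr|\le\|g-g'\|_\infty,\qquad [g]_h\ge\int\varphi g\dd F-\|g\|_\infty\operatorname{Lip}(\varphi)\,h^{1/\beta},
\end{equation}
where $\operatorname{Lip}$ refers to the norm $|\cdot|$.

\begin{definition}[Resolvable kernel]\label{def:res}
Let $0<\tau\le1/2$ and $r_0\ge0$. A kernel is \emph{$\tau$-resolvable above $r_0$} if
\[
[g_{x,x'}]_{\min\{2r,\tau\}}\ge\tau r\qquad\text{whenever } r=\Delta(x,x')\ge r_0 .
\]
It is \emph{resolvable} if this holds with $r_0=0$ for some $\tau$.
\end{definition}

In words, two vertices at distance $r$ can be told apart by someone who knows the other positions only to within $2r$. The factor $2$ is what lets one scale reveal the next. The property is preserved when $\tau$ decreases, and a random perturbation creates it.

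\begin{proposition}[Perturbed kernels are resolvable]\label{prop:res}
Let $\kappa=\kappa_0+\sum_j\sigma_jG_j$, where $\kappa_0$ and $\sigma_j\ge0$ are deterministic and $\|\kappa\|_\alpha\le L$ for every realization. Suppose that $\sigma_j\ge\sigma$ for all $j\le J$, where $0<\sigma\le1/2$ and $J\le\infty$. There is a constant $a_0$ such that for every positive $\tau$ with $2^{-J}\le\tau\le\sigma^{a_0}$, the following holds with probability at least $1-\exp(-\tau^{-1/a_0})$. The kernel $\kappa$ is $\tau$-resolvable above $2^{-\beta J}$, and it is $\tau$-resolvable above $0$ if $\alpha>1$.
\end{proposition}

\section{Main results}
Section~\ref{sec:entry} defines an estimator $\hat P(h)$ with bandwidth $h$. It uses only $A$ and $(\alpha,d,b,\rho_n)$. It runs in time $n^{O(\lceil\alpha\rceil)}$, counting singular value decompositions and linear programs as polynomial-time operations. Write $\hat P=\hat P(h_n)$ and $\bar P=\hat P(\bar h_n)$.

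\begin{theorem}[Optimal rates in polynomial time for perturbed kernels]\label{thm:smoothed}
Let $\alpha>0$ be a non-integer, $0<\sigma\le1/2$ and $0<\zeta\le1/3$. Let $\kappa_0$ be any deterministic kernel such that $\kappa=\kappa_0+\sigma G$ lies in $\Ha(L)$ for every realization of $G$. Put $K=(\sigma^{-1}\log(1/\zeta))^a$. With probability at least $1-\zeta$ over $G$, the kernel $\kappa$ is such that for all $n$ and $\rho_n$, and $A\sim\mathrm{LPG}(\kappa,F;\rho_n)$,
\begin{gather}
\rho_n^{-1}\|\bar P-P\|_{\max}\le K\bar\epsilon_n\quad\text{with high probability},\label{eq:max}\\
(n\rho_n)^{-2}\,\E\|\hat P-P\|_F^2\le\rho_n^{-2}\max_{i,j}\E(\hat P_{ij}-P_{ij})^2\le K\epsilon_n^2 .\label{eq:mse}
\end{gather}
\end{theorem}

For $d=1$ and $\rho_n=1$, the quantity $\epsilon_n^2$ has the order of the minimax rate \eqref{eq:glz}.

\begin{remark}[Size of the perturbation]
The theorem is non-asymptotic, so $\kappa_0$ and $\sigma$ may depend on $n$. The perturbation has H\"older norm $O(\sigma)$. A fixed $\sigma$ costs a constant factor, and $\sigma=n^{-t}$ costs a factor of order $n^{at}$. Inverse polynomial perturbations therefore suffice to come arbitrarily close to the minimax exponent. The range requirement is harmless, because any $[0,1]$-valued kernel meets it after an affine shrinkage of size $O(\sigma)$.
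\end{remark}

Let $A^{(r)}$ denote the spectral truncation of $A$ to its $r$ eigenvalues of largest modulus.

\begin{theorem}[Lower bounds for perturbed kernels]\label{thm:lower}
In the setting of Theorem~\ref{thm:smoothed}, let $F$ be uniform, let $\kappa_0$ and $\sigma$ be fixed, and suppose that $1/4\le\kappa\le3/4$ for every realization. Probabilities now refer jointly to $G$, the positions and $A$. There is $c>0$, depending also on $\sigma$, such that the following hold.
\begin{enumerate}
\item For all large $n$, every estimator $\tilde P$, even one that knows $\kappa_0$ and $\sigma$, satisfies
\[
\pr\bigl(\rho_n^{-1}\|\tilde P-P\|_{\max}\ge c\,\bar\epsilon_n\bigr)\ge\tfrac12,\qquad (n\rho_n)^{-2}\,\E\|\tilde P-P\|_F^2\ge c\,h_n^{2\alpha}.
\]
\item If $\rho_n=1$, then with probability tending to one,
\[
\min_{0\le r\le n}n^{-2}\|A^{(r)}-P\|_F^2\ge c\,n^{-2\alpha/(2\alpha+d)} .
\]
\end{enumerate}
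\end{theorem}

So \eqref{eq:max} is optimal, including its logarithms, and \eqref{eq:mse} is optimal whenever its nonparametric term dominates. The term $\bar h_n^\alpha$ is the error of regression with known positions, and $\delta_n$ is the error of locating vertices with a known kernel. For a perturbed kernel, not knowing either costs only the sum of the two. Part 2 covers every data-driven choice of rank, and it also bounds the squared entrywise error from below.

\subsection{Extension to almost every kernel}
A Borel subset of a Banach space is \emph{prevalent} if some compactly supported probability measure gives full mass to all of its translates \cite{hsy}. In finite dimensions this is equivalent to having full Lebesgue measure. Prevalent sets are dense.

\begin{theorem}[Generic kernels]\label{thm:generic}
Fix $\alpha>0$ and $F$. In each case below, \eqref{eq:max} and \eqref{eq:mse} hold for every $[0,1]$-valued kernel $\kappa$ in the stated subset of $\Ha$ and all $n\ge n_0(\kappa)$.
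\begin{enumerate}
\item If $\alpha\ne1$, an open dense set, with $K$ a constant depending on $\kappa$. If $\alpha>1$, this set is also prevalent.
\item If $\alpha<1$ and $\omega_n\to\infty$ is any prescribed sequence, a prevalent set, with $K=\omega_n$.
\item If $\alpha=1$, a prevalent set, with $K=(\log n)^{a(\kappa)}$.
\end{enumerate}
\end{theorem}

\subsection{A multiscale spectral embedding}\label{sec:alg}
Fix a reference set $W\subset[n]$ with $n/4\le|W|\le n/2$. Let $T=\lceil\log_2n\rceil$. Choose disjoint subsets $\Col_1,\Row_1,\dots,\Col_T,\Row_T$ of $W$ with
\[
|\Col_t|=|\Row_t|=n_t=\Bigl\lfloor\frac{n}{16(T-t+1)^2}\Bigr\rfloor .
\]
Put $V_t=[n]\setminus\bigcup_{s\le t}(\Col_s\cup\Row_s)$. Starting from $\hat\Delta_0\equiv0$ on $V_0=[n]$, round $t=1,\dots,T$ builds a pseudometric $\hat\Delta_t$ on $V_t$.
\begin{enumerate}
\item \emph{Group the columns.} For each $s\in\{2^{-1},\dots,2^{-T}\}$, choose a maximal set of centers in $\Col_t$ whose pairwise $\hat\Delta_{t-1}$-distances exceed $s$. Assign each vertex of $\Col_t$ to a nearest center. Let $\Pi_s$ be the orthogonal projection of $\mathbb R^{\Col_t}$ that averages within the resulting cells.
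\item \emph{Denoise locally.} Consider the pair $(S,\Pi)=(\Row_t,I)$, together with all pairs
\[
S=\{k'\in\Row_t:\hat\Delta_{t-1}(k,k')\le s\},\qquad\Pi=\Pi_s\qquad(k\in\Row_t,\ s\text{ as above}).
\]
For each pair and each $q\in\{1,2,4,\dots,2^T\}$, truncate $A_{S,\Col_t}\Pi$ to its $q$ largest singular values. Collect the rows of all these truncations in a list $\mathcal L_t$.
\item \emph{Embed the remaining vertices.} Let $\mathcal F_t=\{\operatorname{sign}(u-v):u,v\in\mathcal L_t\}$. For $i,j\in V_t$ set
\[
Z_i^{(t)}=\Bigl(\frac{\langle f,A_{i,\Col_t}\rangle}{n_t\rho_n}\Bigr)_{f\in\mathcal F_t},\qquad\hat\Delta_t(i,j)=\|Z^{(t)}_i-Z^{(t)}_j\|_\infty .
\]
\end{enumerate}
Since $|\mathcal L_t|\lesssim n^2\log^2n$, we have $|\mathcal F_t|\le n^5$. The procedure does not use $\alpha,d,L,b$ or $\tau$. It can try every radius and rank because a useless sign vector does no harm beyond enlarging a union bound.

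The output is $Z_i=Z_i^{(T)}$ for $i\notin W$. Its noiseless counterpart is the map
\[
\Phi(x)=\Bigl(n_T^{-1}\sum_{l\in\Col_T}f_l\,\kappa(x,X_l)\Bigr)_{f\in\mathcal F_T}.
\]
If $\kappa\in\Ha(L)$, every coordinate of $\Phi$ has H\"older norm at most $L$.

\begin{theorem}[Uniform recovery of the latent metric]\label{thm:embed}
For any $[0,1]$-valued kernel, with high probability,
\begin{equation}\label{eq:noise}
\max_{i\notin W}\|Z_i-\Phi(X_i)\|_\infty\le C_0\delta_n,
\end{equation}
where $C_0$ depends only on $\nu$. If $\kappa\in\Ha(L)$ is $\tau$-resolvable above $1/n$, then with high probability,
\begin{equation}\label{eq:bilip}
\tfrac{\tau}{2}\Delta_{ij}-\tau^{-a}r_n\le\|Z_i-Z_j\|_\infty\le L\Delta_{ij}+2C_0\delta_n\qquad\text{for all }i,j\notin W.
\end{equation}
If in addition $\alpha>1$ and $r_n\le\tau^a$, then with high probability,
\begin{equation}\label{eq:immersion}
\|\Phi(x)-\Phi(x')\|_\infty\ge\tfrac{\tau}{8}|x-x'|\qquad\text{for all }x,x'\in\X.
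\end{equation}
\end{theorem}

\subsection{Related works}
Minimax rates for estimating $P$ are due to \cite{glz} for dense graphs; see \cite{ktv} for sparse graphs. Xu \cite{xu} proved the rate $(n\rho_n)^{-2\alpha/(2\alpha+d)}$ for singular value thresholding. Theorem~\ref{thm:lower} shows that in dense graphs this is its typical behavior. The lower bound of \cite{lg} is a worst case over kernels and latent distributions, so it is consistent with our results.

Several efficient methods average over estimated neighbors. Neighborhood smoothing \cite{zlz} has mean squared error of order $(\log n/n)^{1/2}$ for Lipschitz graphons. For H\"older matrices with homoskedastic noise, the bound of \cite[Theorem~1]{spd} for two-sided nearest neighbors contains an additive term $n^{-1/2}$. For square matrices with $d=1$, that term is compatible with \eqref{eq:glz} only if $\alpha\le1/3$. Feng \cite{feng} combines matching with local principal components in nonlinear factor models. Under informativeness conditions this attains the uniform rate of regression in one argument, whereas $\bar h_n^\alpha$ is the faster rate that uses all $n^2$ entries.

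The rate \eqref{eq:glz} has been reached efficiently under shape constraints. Chan and Airoldi \cite{ca} treat Lipschitz graphons with strongly monotone degrees. The closest work is that of Janssen, Lin and Smith \cite{jls}. They obtain $n^{-2\alpha/(\alpha+1)+\varepsilon}$ for Robinson graphons on $[0,1]$ that vanish at a prescribed rate at the boundary of their support. Such kernels form a nowhere dense subset of $\Ha$.

We borrow several ideas. Refinement in rounds on fresh vertices is used for seriation in \cite{js,jls}, and iterated regrouping by edge densities appears in \cite{caf}. The sign vectors of step 3 are the device behind minimum distance density estimation \cite{yatracos}. The weights in Section~\ref{sec:entry} resemble balancing weights \cite{zub}. For $\alpha>1$, Proposition~\ref{prop:res} is a quantitative relative of the prevalent Whitney embedding theorem \cite{syc}. Prevalence was used to study nonparametric rates by Fraysse \cite{fraysse}. To our knowledge, resolvability, its genericity for rough kernels, and the resulting optimal polynomial-time rates are new.

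\section{Implications for inference}
\subsection{Entrywise bound for $P$}\label{sec:entry}
Split $[n]$ into three parts of nearly equal size, and compute the embedding with each part in turn as $W$. Let $V=[n]\setminus W$. For $i\in V$, let $w_i\in\mathbb R^V$ minimize
\begin{equation}\label{eq:lp}
\mathcal B_i(w)=\sum_{k\in V}|w_k|\,\|Z_k-Z_i\|_\infty^{\max\{\alpha,1\}}+\max_p\Bigl|\sum_{k\in V}w_k\,p(Z_k-Z_i)\Bigr|
\end{equation}
subject to
\begin{equation}\label{eq:feas}
\sum_kw_k=1,\qquad\|w\|_1\le B,\qquad\|w\|_\infty\le B/(nh^d).
\end{equation}
Here $p$ ranges over the monomials of degrees $1,\dots,\ell$, and the second term is absent if $\alpha\le1$. The constant $B=B(\alpha,d,b)\ge2$ is that of Lemma~\ref{lem:weights}. This is a linear program of size $n^{O(\lceil\alpha\rceil)}$, and uniform weights are feasible.

For a pair $i,j$, use the first part $W$ that contains neither vertex. Define $\hat P(h)_{ij}$ to be $w_i^\top A_{V,V}w_j$, clipped to $[0,\rho_n]$.

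\begin{theorem}[Estimation for resolvable kernels]\label{thm:est}
If $\kappa\in\Ha(L)$ is $\tau$-resolvable above $1/n$, then \eqref{eq:max} and \eqref{eq:mse} hold with $K=\tau^{-a}$.
\end{theorem}

\begin{remark}[Other latent spaces]
For $\alpha\le1$, the proofs of Theorems~\ref{thm:embed} and \ref{thm:est} use the latent space only through \eqref{eq:basic}, provided Lemma~\ref{lem:weights} is replaced by uniform weights on a ball. They therefore apply on spheres. Consider the running example of \cite{tc}, namely $\kappa(x,y)=e^{-\|x-y\|_2}$ with uniform positions on the unit sphere of $\mathbb R^3$. Here $\int\kappa(x,y)\,y\dd F(y)=\mu x$ for some $\mu>0$, so linear test functions in \eqref{eq:blur} show that $\kappa$ is resolvable with $\alpha=1$. For $\rho_n=1$ our entrywise error is $O(n^{-1/3}\log^{1/6}n)$. With the eigenvalue decay $\lambda_r\asymp nr^{-3/2}$ reported in \cite{tc}, the bound of \cite[Section~4.1]{tc} is at least of order $r^{-1/2}+r^{5/4}n^{-1/2}\gtrsim n^{-1/7}$.
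\end{remark}

\subsection{Testing for equality of latent positions}
For each pair $i\ne j$, use the embedding assigned to that pair above, and reject $\mathbb H_0:X_i=X_j$ when $\|Z_i-Z_j\|_\infty>2C_0\delta_n$.

\begin{corollary}[Simultaneous level and power]\label{cor:test}
For any kernel, with high probability no true null hypothesis is rejected. If $\kappa\in\Ha(L)$ is $\tau$-resolvable above $1/n$, then with high probability every pair with $\Delta_{ij}\ge\tau^{-a}r_n$ is rejected. If also $\alpha>1$ and $r_n\le\tau^a$, the same is true of every pair with $|X_i-X_j|>32C_0\delta_n/\tau$.
\end{corollary}

The three assertions follow respectively from \eqref{eq:noise}, from \eqref{eq:bilip}, and from \eqref{eq:noise} with \eqref{eq:immersion}. Unlike the test in \cite[Section~4.2]{tc}, this one is conservative. In exchange it covers all pairs at once, and for almost every kernel with $\alpha>1$ it detects separations of order $(\log n/(n\rho_n))^{1/2}$ once $n\rho_n/\log n$ is large.

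\appendix
\section{Proofs of stated results}
Since $\tau\le1/2$, any constant factor can be absorbed into a power $\tau^{-C}$. When $\alpha>1$ we write $\gamma=\min\{1,\alpha-1\}$.

\subsection{Proof of Proposition~\ref{prop:res}}\label{sec:proofres}
Write $H=2^{-j}$. For small $H$, choose a set $\mathcal I_j$ of $\asymp H^{-d}$ indices $l$ such that the supports of the $\psi_{jl}$ are disjoint and contained in $\X$. Define the seminorm
\[
\|g\|_{(j)}=\sum_{l\in\mathcal I_j}\Bigl|\int g\,\psi_{jl}\dd F\Bigr|\le\|g\|_\infty .
\]
Taking $\varphi=\sum_{l\in\mathcal I_j}\pm\psi_{jl}$ in \eqref{eq:blur} gives
\begin{equation}\label{eq:blur2}
[g]_h\ge\|g\|_{(j)}-C\|g\|_\infty h^{1/\beta}/H .
\end{equation}

\subsubsection*{Anti-concentration at one level}
Fix a constant $\vartheta\ge2$. We claim that if $j\le J$ and $H\le\min\{\sigma,c\}$, then with probability at least $1-\exp(-cH^{-d})$,
\begin{equation}\label{eq:level}
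\|g_{x,x'}\|_{(j)}\ge c_1\sigma H^\alpha\min\{1,|x-x'|/H\}\qquad\text{whenever }|x-x'|\ge H^\vartheta .
\end{equation}
First note that for $v,v'\in\mathbb R^d$,
\[
\max_k|\psi(v-k)-\psi(v'-k)|\ge c\min\{1,|v-v'|\}.
\]
If $|v-v'|$ exceeds the diameter of the support of $\psi$, this follows from $\sum_k\psi(v-k)=1$. Otherwise it follows from $v-v'=\sum_k(k-v)\{\psi(v-k)-\psi(v'-k)\}$, a sum of boundedly many terms with bounded coefficients.

Fix $x\ne x'$, and choose $k$ with $|\psi_{jk}(x)-\psi_{jk}(x')|\ge c\min\{1,|x-x'|/H\}$. Remove from $\mathcal I_j$ the at most two indices whose supports contain $x$ or $x'$, and call the remainder $\mathcal I'$. Then $k\notin\mathcal I'$. Condition on all coefficients except $\xi_{jkl}=\xi_{jlk}$ for $l\in\mathcal I'$. Because the supports are disjoint and $\psi_{jl}(x)=\psi_{jl}(x')=0$, for $l\in\mathcal I'$ we have
\[
\int g_{x,x'}\psi_{jl}\dd F=e_l+\theta_l\xi_{jkl},\qquad\theta_l=\sigma_jH^\alpha\{\psi_{jk}(x)-\psi_{jk}(x')\}\int\psi_{jl}^2\dd F,
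\]
where the $e_l$ are now fixed. These variables are independent, and each has modulus at least $|\theta_l|/2$ with probability at least $1/2$. By Hoeffding's inequality, at least a quarter of them do so, except with probability $e^{-|\mathcal I'|/8}$. Since $\int\psi_{jl}^2\dd F\asymp H^d$, this proves the inequality in \eqref{eq:level} for the fixed pair.

Take a union bound over pairs in a grid of mesh $H^{(\vartheta+\alpha+2)/\beta}$, which has at most $H^{-C}$ points. Rounding a pair with $|x-x'|\ge H^\vartheta$ to the grid changes its distance by at most a factor $2$, and changes $g_{x,x'}$ uniformly by at most $2LH^{\vartheta+\alpha+2}$. The latter is negligible, since the lower bound is at least $cH^{\vartheta+\alpha}$. This proves the claim.

\subsubsection*{The case $\alpha\le1$}
Let $H_0$ be the power of $2$ in $[\tau^{1/5},2\tau^{1/5})$. By taking $a_0$ large, we can make $H_0^\alpha/\sigma$ smaller than any given constant. Suppose that \eqref{eq:level} holds with $\vartheta=2$ at all levels $j\le J$ with $H\le H_0$. Let $u=|x-x'|\ge2^{-J}$ be positive and write $g=g_{x,x'}$, so that $\|g\|_\infty\le Lu^\alpha$.

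If $u\le H_0^2$, choose $H$ with $u/(2H_0)<H\le u/H_0$. Then $H^2\le u\le H\le H_0$, and in particular $j\le J$. By \eqref{eq:blur2} and \eqref{eq:level},
\[
[g]_{2u^\alpha}\ge\frac uH\,(c_1\sigma H^\alpha-Cu^\alpha)\ge H_0u^\alpha\{c_1\sigma(2H_0)^{-\alpha}-C\}\ge\tau u^\alpha .
\]
If $u>H_0^2$, use $H=H_0$, which is allowed since $H_0\ge\tau\ge2^{-J}$. Then
\[
[g]_\tau\ge c_1\sigma H_0^{\alpha+1}-C\tau/H_0\ge c_1\sigma H_0^2-CH_0^4\ge H_0^5\ge\tau u^\alpha .
\]
In either case $[g]_{\min\{2u^\alpha,\tau\}}\ge\tau u^\alpha$.

\subsubsection*{The case $\alpha>1$}
Use the single level with $\tau^{1/(\alpha+4)}\le H<2\tau^{1/(\alpha+4)}$, and take $\vartheta=(\alpha+2)/\gamma$. For large $a_0$ we have $H\le\min\{1,c_1\}\sigma$. Then \eqref{eq:level} gives $\|g_{x,x'}\|_{(j)}\ge H^{\alpha+1}u$ for $u=|x-x'|\ge H^\vartheta$. For shorter pairs, Lemma~\ref{lem:segment} applied to each $\kappa(\cdot,y)$ gives $\|g_{x,x'}\|_{(j)}\ge(H^{\alpha+1}-CH^{\alpha+2})u$. Hence, for all pairs,
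\[
[g_{x,x'}]_\tau\ge(H^{\alpha+1}-CH^{\alpha+2}-C\tau/H)\,u\ge\tau u .
\]

In both cases every level used has $H\le2\tau^{c}$. The failure probabilities $\exp(-cH^{-d})$ therefore sum to at most $\exp(-\tau^{-1/a_0})$ when $a_0$ is large. \qed

\subsection{Proofs of Theorems~\ref{thm:smoothed} and \ref{thm:generic}}
For Theorem~\ref{thm:smoothed}, apply Proposition~\ref{prop:res} with $J=\infty$ and $\tau=(\sigma/\log(1/\zeta))^{a_0}$, and then apply Theorem~\ref{thm:est}.

We turn to Theorem~\ref{thm:generic}. If $\kappa$ is $\tau$-resolvable above $0$ and $\|\kappa'-\kappa\|_\alpha\le\tau/2$, then $\kappa'$ is $(\tau/2)$-resolvable above $0$, by \eqref{eq:basic} and \eqref{eq:blur}. So resolvable kernels form an open set. For $\alpha<1$ this set is dense, by Proposition~\ref{prop:res} and \eqref{eq:Gnorm} with $\sigma_j\equiv\sigma\to0$.

For prevalence, choose integers $-1=J_0<J_1<\cdots$ with $J_k\ge k$ for $k\ge1$, as follows. If $\alpha\ge1$, take $J_k=k$. If $\alpha<1$, take $J_k$ so large that $\omega_n\ge e^{k+1}$ for all $n>2^{\alpha J_k}$. Set $\sigma_j=k^{-2}$ for $J_{k-1}<j\le J_k$. By \eqref{eq:Gnorm}, the series $G'=\sum_j\sigma_jG_j$ converges in $\Ha$ uniformly in the coefficients. It is thus a continuous function on a compact product of intervals, and its law has compact support.

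Fix any $\kappa_0\in\Ha$ and apply Proposition~\ref{prop:res} with $J=J_k$, $\sigma=k^{-2}$ and $\tau=k^{-2a_0}$, for large $k$. The failure probability is at most $e^{-k^2}$. If $\alpha>1$, it follows that $\kappa_0+G'$ is almost surely resolvable. Together with Theorem~\ref{thm:est}, this proves part 1.

If $\alpha\le1$, the Borel--Cantelli lemma shows that $\kappa_0+G'$ almost surely belongs to
\[
\mathcal G=\bigcup_{m\ge1}\ \bigcup_{k_0\ge2}\ \bigcap_{k\ge k_0}\{\kappa:\kappa\text{ is $k^{-m}$-resolvable above }2^{-\alpha J_k}\}.
\]
The sets in braces are closed by \eqref{eq:blur}, so $\mathcal G$ is Borel and prevalent. Let $k(n)$ be the least $k$ with $2^{-\alpha J_k}\le1/n$. For $[0,1]$-valued $\kappa\in\mathcal G$ and large $n$, Theorem~\ref{thm:est} applies with $K=k(n)^{a(\kappa)}$. If $\alpha=1$, then $k(n)=\lceil\log_2n\rceil$. If $\alpha<1$, then $k(n)\le\log\omega_n$ for large $n$, so eventually $K\le\omega_n$. \qed

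\subsection{Proof of Theorem~\ref{thm:lower}}
Constants in this proof may depend on $\sigma$. Let $\theta$ collect the coefficients of $G$ and the positions. Write $P(\theta)$ for the probability matrix and $\pr_\theta$ for the conditional law of $A$. Since $1/4\le\kappa\le3/4$,
\begin{equation}\label{eq:kl}
\mathrm{KL}(\pr_{\theta'}\,\|\,\pr_\theta)\le6\rho_n^{-1}\|P(\theta')-P(\theta)\|_F^2 .
\end{equation}
With $H=2^{-j}$ and $\mathcal I_j$ as in Section~\ref{sec:proofres}, put $v_k=(\psi_{jk}(X_i))_{i\le n}$ for $k\in\mathcal I_j$. These vectors have disjoint supports. Every level used below has $nH^d\ge n^c$. By Chernoff's bound, with probability tending to one,
\begin{equation}\label{eq:vk}
\|v_k\|_2^2\asymp nH^d\quad\text{and}\quad\|v_k\|_\infty\ge c\qquad\text{for all }k\in\mathcal I_j .
\end{equation}

\subsubsection*{Maximum error}
Let $\pi_1,\dots,\pi_M$ be maps that preserve the law of $\theta$, with $M\to\infty$. Suppose that, for $\theta$ in a set of probability at least $3/4$, the matrices $P(\pi_s\theta)$ are pairwise at least $2\varepsilon$ apart in $\|\cdot\|_{\max}$ and $\mathrm{KL}(\pr_{\pi_s\theta}\|\pr_\theta)\le\frac14\log M$ for all $s$. For such $\theta$, Fano's inequality gives
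\[
\frac1M\sum_s\pr_{\pi_s\theta}\bigl(\|\tilde P-P(\pi_s\theta)\|_{\max}\ge\varepsilon\bigr)\ge1-\frac{\frac14\log M+\log2}{\log M}\ge\frac23 .
\]
Integrating over $\theta$ yields $\pr(\|\tilde P-P\|_{\max}\ge\varepsilon)\ge1/2$. We use two families of maps, with a small constant $c_0$.

First take $H\asymp c_0\bar h_n$. For each unordered pair of distinct $k,l\in\mathcal I_j$, let $\pi_{kl}$ replace $\xi_{jkl}$ by $\xi_{jkl}-\operatorname{sign}(\xi_{jkl})$. This preserves the uniform law and changes $P$ by
\begin{equation}\label{eq:flip}
\pm\rho_n\sigma H^\alpha(v_kv_l^\top+v_lv_k^\top).
\end{equation}
Different pairs change disjoint sets of entries. Here $\log M\gtrsim\log n$, and on \eqref{eq:vk} the divergence is $O(n^2\rho_nH^{2\alpha+2d})=O(c_0^{2\alpha+2d}\log n)$. So we may take $\varepsilon\asymp\rho_n\bar h_n^\alpha$.

Second, divide $[0,1]$ into an even number of intervals of length $u$, where $u^\beta\asymp c_0\delta_n$, and pair adjacent intervals. Let $\pi_i$ translate the first coordinate of $X_i$ into the paired interval, giving $X_i'$ with $|X_i-X_i'|=u$. Here $M=n$, and the divergence is $O(n\rho_nu^{2\beta})=O(c_0^2\log n)$. By Proposition~\ref{prop:res}, there is a constant $\tau$ such that $\kappa$ is $\tau$-resolvable above $0$ with probability at least $0.9$. In that case $g=g_{X_i,X_i'}$ satisfies $\|g\|_{L^1(F)}\ge\tau u^\beta$ and $\|g\|_\infty\le Lu^\beta$, so $F\{|g|\ge\tau u^\beta/2\}\ge\tau/(2L)$. With probability tending to one, for every $i$ this set contains two positions $X_l$ with $l\ne i$. Given $i'\ne i$, one of them has $l\ne i'$, and the entry $(i,l)$ separates $P(\pi_i\theta)$ from $P(\pi_{i'}\theta)$. So we may take $\varepsilon\asymp\rho_n\delta_n$. The larger of the two choices gives the bound.

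\subsubsection*{Mean squared error}
Use the maps $\pi_{kl}$ with $H\asymp c_0h_n$. On \eqref{eq:vk} each divergence is at most $1/2$. Consider the squared error restricted to the entries changed by \eqref{eq:flip}. By Le Cam's two-point bound, its expectations at $\theta$ and at $\pi_{kl}\theta$ sum to at least $c\rho_n^2H^{2\alpha}(nH^d)^2$. Integrate over $\theta$ and add over the $\asymp H^{-2d}$ pairs. This gives $\E\|\tilde P-P\|_F^2\ge cn^2\rho_n^2H^{2\alpha}$ and completes part 1.

\subsubsection*{Spectral truncation at small rank}
Let $r_*=\lceil n^{d/(2\alpha+d)}\rceil$. Choose $j$ and disjoint $\mathcal I',\mathcal I''\subset\mathcal I_j$ of equal size $N$, where $N\asymp H^{-d}\asymp r_*$ and $N/r_*$ exceeds a large constant. Define the linear map
\[
\mathcal M(Q)=\Bigl(\frac{v_k^\top Qv_l}{\sigma H^\alpha\|v_k\|_2^2\|v_l\|_2^2}\Bigr)_{k\in\mathcal I',\,l\in\mathcal I''}.
\]
It does not increase rank, and on \eqref{eq:vk} it satisfies $\|\mathcal M(Q)\|_F\lesssim\|Q\|_F/(nH^{\alpha+d})$. We have $\mathcal M(P)=M_0+\Xi$, where $\Xi=(\xi_{jkl})$ has independent entries and $M_0$ depends only on the positions and the other coefficients.

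Let $\Xi'$ be an independent copy of $\Xi$. With probability tending to one, $\|\Xi-\Xi'\|_F^2\ge N^2/2$ and $\|\Xi-\Xi'\|^2\le CN$. Then $\Xi-\Xi'$ is at Frobenius distance more than $N/2$ from every matrix of rank at most $2r_*$. On this event $M_0+\Xi$ and $M_0+\Xi'$ cannot both be within $N/4$ of rank $r_*$. They are independent given $M_0$, so each is that close with probability $o(1)$. Hence, with probability tending to one, every $Q$ of rank at most $r_*$ satisfies
\[
\|Q-P\|_F\gtrsim NnH^{\alpha+d}\asymp n\cdot n^{-\alpha/(2\alpha+d)} .
\]

\subsubsection*{Spectral truncation at large rank}
Let $u_1,\dots,u_{r_*}$ be the leading orthonormal eigenvectors of $A$. For $r\ge r_*$ we have $(A^{(r)}-P)u_k=Eu_k$. It suffices to show that $\|Eu_k\|_2\gtrsim\sqrt n$ for all $k\le r_*$, since then $\|A^{(r)}-P\|_F^2\gtrsim nr_*$.

Let $q=\lceil n/\log n\rceil$. Rounding the row positions to a grid shows that $P$ is within $Cnq^{-\beta/d}$ of rank $q$ in Frobenius norm. So $q\,s_{2q}(P)^2\lesssim n^2q^{-2\beta/d}$, and $s_{2q}(P)=o(\sqrt n)$. We have $\|E\|_F^2\ge n^2/16$ always, and $\|E\|\le C\sqrt n$ with high probability by \eqref{eq:bvh}. As $r_*+2q=o(n)$, these imply $s_{r_*+2q}(E)\ge\sqrt n/5$. Weyl's inequality then gives $s_{r_*}(A)\ge\sqrt n/6$.

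Condition on $P$, and let $\mathcal U$ be the span of its $2q$ leading eigenvectors. For a fixed unit vector $v$, the quantity $\|Ev\|_2$ is a convex $\sqrt2$-Lipschitz function of independent bounded variables, and $\E\|Ev\|_2^2\ge3n/16$. Talagrand's inequality \cite[Theorem~7.12]{blm} says that such a function deviates from its median by more than $t$ with probability at most $4e^{-ct^2}$. Thus $\pr(\|Ev\|_2\le\sqrt n/3)\le Ce^{-cn}$. A union bound over a net of size $e^{O(q)}$, together with $\|E\|\le C\sqrt n$, shows that with probability tending to one $\|Ev\|_2\ge\sqrt n\|v\|_2/4$ for all $v\in\mathcal U$.

Write $u_k=v+v'$ with $v\in\mathcal U$ and $v'\perp\mathcal U$. Projecting the eigenvalue equation onto $\mathcal U^\perp$ gives
\[
(\sqrt n/6-o(\sqrt n))\|v'\|_2\le\|Eu_k\|_2 .
\]
Consequently $\sqrt n\|v\|_2/4\le\|Eu_k\|_2+\|E\|\|v'\|_2\lesssim\|Eu_k\|_2$. Since $\|v\|_2+\|v'\|_2\ge1$, we obtain $\|Eu_k\|_2\gtrsim\sqrt n$. \qed

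\subsection{Proof of Theorem~\ref{thm:embed}}
Round $t$ reads only the blocks $A_{\Row_t,\Col_t}$ and $A_{V_t,\Col_t}$. All these blocks, over all rounds, involve disjoint sets of vertex pairs. Given the positions, the pairs $(S,\Pi)$ of round $t$ are therefore independent of $A_{\Row_t,\Col_t}$, and $\mathcal F_t$ is independent of $A_{V_t,\Col_t}$. Bernstein's inequality and a union bound give, with high probability,
\begin{equation}\label{eq:bern}
|\langle f,E_{i,\Col_t}\rangle|\lesssim\sqrt{n_t\rho_n\log n}+\log n\qquad\text{for all }t,\ f\in\mathcal F_t,\ i\in V_t,
\end{equation}
with a constant depending only on $\nu$. Taking $t=T$ proves \eqref{eq:noise} and the upper bound in \eqref{eq:bilip}. Later union bounds are also over polynomially many events, and are handled by increasing $\nu$ in the individual estimates.

\subsubsection*{Choice of scales}
Let $R_*=\tau^{-a_1}r_n$, where $a_1$ is a large constant. The other constants in this proof do not depend on $a_1$. If $R_*>\tau$, the lower bound in \eqref{eq:bilip} is trivial for $a\ge a_1$, so assume $R_*\le\tau$. Put
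\[
R_t=2^{T-t}R_*,\qquad\eta_t=\frac{\tau R_t}{128L},\qquad m_t=n_t\eta_t^D .
\]
Let $t_0$ be the first round with $R_{t_0}\le\tau$. Since $r_n\ge n^{-1/2}$, we have $R_1>1$, and so $R_{t_0}>\tau/2$. For large $a_1$ we have $\eta_t\ge r_n$. Using $n_t\asymp n/(T-t+1)^2$ and $\sup_k(k+1)^44^{-k}<\infty$, we obtain for $t\ge t_0$
\begin{gather}
\frac{\log n}{n_t\rho_n}+\frac1{n_t^2\rho_nR_t^{2D}}\lesssim\tau^{2a_1}R_t^2,\label{eq:budget}\\
m_t^2\ge\rho_nm_t^2\ge(n_t/n)^2(n^2\rho_n)^{1/(D+1)}\ge\log^4n .\label{eq:mlarge}
\end{gather}

\subsubsection*{Conditions on the positions}
The following two properties hold with high probability, and we condition on positions that satisfy them.

First, let $U$ be $[n]\setminus W$ or one of the sets $\Col_t,\Row_t$. Then
\begin{equation}\label{eq:count}
|\{k\in U:\Delta(x,X_k)\le r\}|\asymp|U|r^D\qquad\text{for all }x\in\X,\ r_n\le r\le1 .
\end{equation}
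Indeed, $|U|r_n^D\ge n^c$, so Chernoff's bound applies to dyadic radii and to centers in a net of polynomial size. Other balls are sandwiched between these.

Second, for every $t\ge t_0$ and $i,j\in V_t$ with $\Delta_{ij}\ge R_t$, there is $\varphi:\X\to[-1,1]$ such that
\begin{equation}\label{eq:witness}
\frac1{n_t}\sum_{l\in\Col_t}\ \min_{z:\,\Delta(X_l,z)\le\min\{2\Delta_{ij},\tau\}}\{\varphi(z)g_{X_i,X_j}(X_l)\}\ge\tfrac34\tau\Delta_{ij}.
\end{equation}
To see this, condition on $X_i,X_j$, and use resolvability to choose $\varphi$ for which the summands have mean at least $\frac78\tau\Delta_{ij}$. They are independent and bounded by $L\Delta_{ij}$. Hoeffding's inequality bounds the failure probability by $e^{-cn_t\tau^2}$, which suffices by \eqref{eq:budget} when $a_1$ is large.

\subsubsection*{The induction}
We show that with high probability, for all $t\ge t_0$ and $i,j\in V_t$,
\begin{equation}\label{eq:inv}
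\hat\Delta_t(i,j)\le L\Delta_{ij}+\frac{\tau R_t}{32},\qquad\text{and}\qquad\hat\Delta_t(i,j)\ge\frac\tau2\Delta_{ij}\ \text{ if }\Delta_{ij}\ge R_t .
\end{equation}
By \eqref{eq:bern} and \eqref{eq:budget}, the noise in each coordinate of $Z_i^{(t)}$ is at most $\tau R_t/64$. This gives the first inequality. For the second, fix $t$, assume \eqref{eq:inv} for round $t-1$ if $t>t_0$, and drop the subscript from $R_t,\eta_t,m_t$. For $i\in V_t$, let
\[
S_i^0=\{k\in\Row_t:\Delta_{ik}\le\eta\},
\]
so that $|S_i^0|\asymp m$ by \eqref{eq:count}.

\subsubsection*{Selecting a partition and row sets}
We claim that among the pairs used in step 2 there are pairs $(S_i,\Pi)$, $i\in V_t$, with a common $\Pi$, such that the following hold.
\begin{itemize}
\item[(a)] Each $l\in\Col_t$ is within $\Delta$-distance $\min\{2R,\tau\}$ of the center $c(l)$ of its cell.
\item[(b)] $S_i\supset S_i^0$, and the positions in $S_i$ lie in a $\Delta$-ball of radius $2R/\tau$.
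\item[(c)] With high probability, $\|E_{S_i,\Col_t}\Pi\|^2\le\tau^{-C}\rho_n(m+n_t/m)$.
\end{itemize}
Note that (b) and \eqref{eq:count} imply $|S_i|\le\tau^{-C}|S_i^0|$.

If $t=t_0$, take $S_i=\Row_t$ and $\Pi=I$, with singleton cells. Then (a) is trivial, and (b) holds since $2R/\tau>1$. Also $n_t\le\tau^{-C}m$, and $\log n\le n_t\rho_n$ by \eqref{eq:budget}. So (c) follows from the first bound of Lemma~\ref{lem:norm}.

If $t>t_0$, take the dyadic $s\in[\tau R/2,\tau R)$. It is among the radii tried, because $r_n\le s\le1/4$. Since $R_{t-1}=2R\le\tau$, the induction hypothesis gives, for $k,l\in V_{t-1}$,
\begin{equation}\label{eq:sandwich}
\Delta_{kl}\le16\eta\ \Longrightarrow\ \hat\Delta_{t-1}(k,l)\le\frac{3\tau R}{16}<\frac s2,\qquad\qquad\hat\Delta_{t-1}(k,l)\le s\ \Longrightarrow\ \Delta_{kl}<2R .
\end{equation}
Take $\Pi=\Pi_s$. By maximality, each column is within $\hat\Delta_{t-1}$-distance $s$ of its center, which proves (a). Let $S_i$ be the $\hat\Delta_{t-1}$-ball of radius $s$ in $\Row_t$ around the first member of $S_i^0$. Then \eqref{eq:sandwich} proves (b).

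Distinct centers are more than $s$ apart. By \eqref{eq:sandwich} and the triangle inequality, each cell therefore contains every column within $\Delta$-distance $16\eta$ of its center. So each cell has at least $cm$ members, and there are $O(n_t/m)$ cells. Lemma~\ref{lem:norm} gives
\[
\|E_{S_i,\Col_t}\Pi\|^2\lesssim\rho_n(|S_i|+n_t/m+\log^2n)+m^{-1}\log^3n .
\]
By \eqref{eq:mlarge}, both logarithmic terms are at most $\rho_nm$. This proves (c).

\subsubsection*{The list approximates every averaged row}
Let $M=P_{S_i,\Col_t}\Pi$ and $\eta'=\eta(|S_i^0|/|S_i|)^{1/2}\ge\tau^CR$. By (b) and \eqref{eq:basic}, the positions in $S_i$ can be covered by $q\le\tau^{-C}$ balls of radius $\eta'$. We may take $q$ to be a power of $2$ not exceeding $2^T$. Replacing each row position by the center of its ball shows that $M$ is within Frobenius distance
\[
L\eta'\rho_n\sqrt{n_t|S_i|}=L\eta\rho_n\sqrt{n_t|S_i^0|}
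\]
of a matrix of rank at most $q$. Moreover, by (c) and \eqref{eq:budget},
\[
\frac{8q\,\|E_{S_i,\Col_t}\Pi\|^2}{\rho_n^2n_t|S_i^0|}\le\tau^{-C}\Bigl(\frac1{n_t\rho_n}+\frac1{\rho_nm^2}\Bigr)\le\tau^{2a_1-C}R^2\le\eta^2
\]
for large $a_1$. Let $\hat M$ be the rank $q$ truncation of $A_{S_i,\Col_t}\Pi$. Lemma~\ref{lem:svd} gives $\|\hat M-M\|_F\le2L\eta\rho_n\sqrt{n_t|S_i^0|}$. Hence some row indexed by $k\in S_i^0$ has Euclidean error at most $2L\eta\rho_n\sqrt{n_t}$. Call this row of $\hat M$ the vector $\hat u_i\in\mathcal L_t$. Since $\Delta_{ik}\le\eta$,
\begin{equation}\label{eq:list}
\|\hat u_i-P_{i,\Col_t}\Pi\|_1\le\sqrt{n_t}\,\|\hat u_i-P_{i,\Col_t}\Pi\|_2\le3L\eta\,\rho_nn_t .
\end{equation}
The vector $\hat u_i$ is constant on cells, because it lies in the row space of $A_{S_i,\Col_t}\Pi$.

\subsubsection*{Halving the resolution}
Let $\Delta_{ij}\ge R$, and put $v=(P_{i,\Col_t}-P_{j,\Col_t})\Pi$. With $\varphi$ from \eqref{eq:witness}, the vector $(\varphi(X_{c(l)}))_l$ is constant on cells and bounded by one. By (a) and \eqref{eq:witness},
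\[
\|v\|_1\ge\sum_{l\in\Col_t}\varphi(X_{c(l)})(P_{il}-P_{jl})\ge\tfrac34\tau\Delta_{ij}\,\rho_nn_t .
\]
The vector $f=\operatorname{sign}(\hat u_i-\hat u_j)\in\mathcal F_t$ is also constant on cells. By \eqref{eq:list},
\[
\langle f,P_{i,\Col_t}-P_{j,\Col_t}\rangle=\langle f,v\rangle\ge\|v\|_1-2\|v-(\hat u_i-\hat u_j)\|_1\ge\|v\|_1-12L\eta\,\rho_nn_t .
\]
As $12L\eta\le\tau R/8$, accounting for the noise gives
\[
\hat\Delta_t(i,j)\ge\tfrac34\tau\Delta_{ij}-\tfrac18\tau R-\tfrac1{32}\tau R\ge\tfrac12\tau\Delta_{ij}.
\]
This completes the induction.

\subsubsection*{Wrapping up}
At $t=T$, \eqref{eq:inv} gives $\|Z_i-Z_j\|_\infty\ge\frac\tau2\Delta_{ij}-R_*$, which proves \eqref{eq:bilip}. Now let $\alpha>1$. By \eqref{eq:count}, each point of $\X$ is within $r_n$ of some $X_i$ with $i\notin W$. With \eqref{eq:noise}, this gives
\[
\|\Phi(x)-\Phi(x')\|_\infty\ge\tfrac\tau2|x-x'|-CR_*\qquad\text{for all }x,x'\in\X.
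\]
The right side is at least $\frac\tau4|x-x'|$ when $|x-x'|\ge u:=4CR_*/\tau$. For shorter pairs, Lemma~\ref{lem:segment} gives the lower bound $(\frac\tau4-Cu^\gamma)|x-x'|$. If $r_n\le\tau^a$ with $a$ large, then $R_*\le\tau$, $u\le1$ and $Cu^\gamma\le\tau/8$. This proves \eqref{eq:immersion}. \qed

\subsection{Proof of Theorem~\ref{thm:est}}
Fix one of the three parts $W$, and let $h\in\{h_n,\bar h_n\}$. If $\alpha>1$ and the condition $r_n\le\tau^a$ of Theorem~\ref{thm:embed} fails, then $\epsilon_n\gtrsim r_n^\alpha\ge\tau^{a\alpha}$. The result is then trivial, because all errors are at most $\rho_n$. We may therefore work on the event where the conclusions of Theorem~\ref{thm:embed} and Lemma~\ref{lem:weights} hold. Given the positions, this event and the weights are independent of $A_{V,V}$.

\subsubsection*{Bounding the objective}
Let $\mathcal B_i^0$ be the functional \eqref{eq:lp} with each $Z_k$ replaced by $\Phi(X_k)$. All coordinates are bounded, so \eqref{eq:noise} gives $|\mathcal B_i(w)-\mathcal B_i^0(w)|\lesssim\delta_n$ for every feasible $w$.

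Let $w^*$ be the weights of Lemma~\ref{lem:weights}. The first term of $\mathcal B_i^0(w^*)$ is $O(h^\alpha)$, because $\beta\max\{\alpha,1\}=\alpha$. For each monomial $p$, the function $p(\Phi(\cdot)-\Phi(X_i))$ has bounded H\"older norm and vanishes at $X_i$. Since $w^*$ reproduces its Taylor polynomial, the second term is also $O(h^\alpha)$. By optimality of $w_i$,
\begin{equation}\label{eq:obj}
\mathcal B_i(w_i)+\mathcal B_i^0(w_i)\lesssim h^\alpha+\delta_n .
\end{equation}

\subsubsection*{Bounding the bias}
We claim that
\begin{equation}\label{eq:bias}
\sup_{y\in\X}\Bigl|\sum_kw_{ik}\kappa(X_k,y)-\kappa(X_i,y)\Bigr|\le\tau^{-C}(h^\alpha+\delta_n).
\end{equation}
If $\alpha\le1$, then \eqref{eq:bilip} gives
\[
|\kappa(X_k,y)-\kappa(X_i,y)|\le L\Delta_{ik}\le\tau^{-C}(\|Z_k-Z_i\|_\infty+r_n).
\]
Since $r_n\le h^\alpha+\delta_n$, the claim follows from \eqref{eq:feas} and \eqref{eq:obj}. If $\alpha>1$, apply Lemma~\ref{lem:chart} to $g=\kappa(\cdot,y)$ at $x=X_i$. It bounds the left side of \eqref{eq:bias} by $\tau^{-C}\mathcal B_i^0(w_i)$, and \eqref{eq:obj} again applies.

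Using \eqref{eq:bias} in each argument in turn, with $\|w_j\|_1\le B$, we obtain
\[
|w_i^\top P_{V,V}w_j-P_{ij}|\le\rho_n\tau^{-C}(h^\alpha+\delta_n).
\]

\subsubsection*{Bounding the noise}
Let $m=nh^d$. By \eqref{eq:feas}, $\|w_i\|_2^2\le B^2/m$. Conditionally, $w_i^\top E_{V,V}w_j$ is a sum of independent centered terms, each $O(m^{-2})$, with total variance $O(\rho_nm^{-2})$.

For $h=\bar h_n$ we have $\log n/(\rho_nm^2)=h^{2\alpha}\le1$. Bernstein's inequality then bounds all these sums by $C\rho_nh^\alpha$ with high probability, which proves \eqref{eq:max}. For $h=h_n$ the variance is $O(\rho_n^2h^{2\alpha})$. Clipping cannot increase the error, and the exceptional event contributes $O(\rho_n^2/n)=O(\rho_n^2\delta_n^2)$ to its second moment. This proves \eqref{eq:mse}. \qed

\section{Technical lemmas}
We use the following result of Bandeira and van Handel \cite[Corollary~3.12 and Remark~3.13]{bvh}. Let $Y$ be a symmetric $N\times N$ matrix whose entries on and above the diagonal are independent and centered. If $|Y_{ij}|\le M$ and $\max_i\sum_j\E Y_{ij}^2\le v^2$, then with universal constants,
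\begin{equation}\label{eq:bvh}
\pr(\|Y\|\ge Cv+t)\le N\exp(-ct^2/M^2).
\end{equation}
It applies to rectangular matrices by symmetric dilation.

\begin{lemma}\label{lem:norm}
Let $Y$ be an $N_1\times N_2$ matrix of independent centered Bernoulli variables with success probabilities at most $\rho_n$, where $N_1,N_2\le n$. With high probability, $\|Y\|^2\lesssim\rho_n(N_1+N_2)+\log n$. If $\Pi$ averages over a fixed partition of the columns into $N$ cells of size at least $m$, then with high probability
\[
\|Y\Pi\|^2\lesssim\rho_n(N_1+N+\log^2n)+m^{-1}\log^3n .
\]
\end{lemma}
\begin{proof}
The first bound is \eqref{eq:bvh}. For the second, $Y\Pi$ has the same norm as the $N_1\times N$ matrix with entries $|I|^{-1/2}\sum_{l\in I}Y_{kl}$, where $I$ runs over the cells. These entries are independent, have variance at most $\rho_n$, and are bounded by $\sqrt n$. By Bernstein's inequality, each exceeds $M=C(\sqrt{\rho_n\log n}+m^{-1/2}\log n)$ in modulus with probability at most $n^{-\nu-4}$. Setting such entries to zero leaves the matrix unchanged with high probability. The mean of the truncated matrix has norm at most $n^{-2}$. Center it and apply \eqref{eq:bvh} with $t=CM\sqrt{\log n}$.
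\end{proof}

The next two lemmas are standard, and we include their short proofs.

\begin{lemma}\label{lem:svd}
Let $\hat M$ be the rank $q$ truncation of $M+Y$. For every $M'$ of rank at most $q$,
\[
\|\hat M-M\|_F\le\|M'-M\|_F+\sqrt{8q}\,\|Y\| .
\]
\end{lemma}
\begin{proof}
Put $x=\|\hat M-M\|_F$ and $y=\|M'-M\|_F$. Expanding $\|M+Y-\hat M\|_F^2\le\|M+Y-M'\|_F^2$ gives $x^2-y^2\le2\langle Y,\hat M-M'\rangle$. As $\hat M-M'$ has rank at most $2q$, the right side is at most $2\sqrt{2q}\,\|Y\|(x+y)$.
\end{proof}

\begin{lemma}\label{lem:weights}
There is $B=B(\alpha,d,b)\ge2$ with the following property. Let $V\subset[n]$ be fixed with $|V|\ge n/2$, and let $h\in\{h_n,\bar h_n\}$. With high probability, for every $i\in V$ there is $w^*$ satisfying \eqref{eq:feas}, supported on $\{k:|X_k-X_i|\le h\}$, such that $\sum_kw_k^*p(X_k)=p(X_i)$ for all polynomials $p$ of degree at most $\ell$.
\end{lemma}
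\begin{proof}
Condition on $X_i$, and take a cube $Q=x_0+[0,h]^d\subset\X$ containing it. Let $v(x)$ be the vector of monomials of degree at most $\ell$ in $(x-x_0)/h$. Let $U=\{k\in V\setminus\{i\}:X_k\in Q\}$ and $\Gamma=(nh^d)^{-1}\sum_{k\in U}v(X_k)v(X_k)^\top$. The density bounds give $\E\Gamma\succeq2cI$, and $nh^d\ge n^{\alpha/(\alpha+d)}$. By Bernstein's inequality applied to each entry, $\Gamma\succeq cI$ and $|U|\le2bnh^d$ with high probability. Set $w_k^*=(nh^d)^{-1}v(X_i)^\top\Gamma^{-1}v(X_k)$ for $k\in U$, and $w_k^*=0$ otherwise. A union bound over $i$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:segment}
Let $\alpha>1$ and $0<|x-x'|\le u\le1$. There are $\tilde x,\tilde x'\in\X$ with $|\tilde x-\tilde x'|=u$ such that every $g$ on $\X$ with $\|g\|_\alpha\le L$ satisfies
\[
\Bigl|\frac{g(x)-g(x')}{|x-x'|}-\frac{g(\tilde x)-g(\tilde x')}{u}\Bigr|\le Cu^\gamma .
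\]
\end{lemma}
\begin{proof}
Take a subcube of $\X$ of side $u$ that contains $x$ and $x'$. It contains points with $\tilde x-\tilde x'=u(x-x')/|x-x'|$. Both quotients are averages of the same directional derivative of $g$, which varies by at most $Cu^\gamma$ on the subcube.
\end{proof}

\begin{lemma}\label{lem:chart}
Let $\alpha>1$. Suppose that $\Phi$ satisfies \eqref{eq:immersion} and that its coordinates have H\"older norm at most $L$. Let $x\in\X$ and $\|g\|_\alpha\le L$. There is a polynomial $p$ of degree at most $\ell$, with no constant term and with coefficients of total modulus at most $\tau^{-C}$, such that for all $x'\in\X$,
\[
|g(x')-g(x)-p(\Phi(x')-\Phi(x))|\le\tau^{-C}\|\Phi(x')-\Phi(x)\|_\infty^\alpha .
\]
\end{lemma}
\begin{proof}
The Jacobian $M$ of $\Phi$ at $x$ satisfies $\|Mv\|_\infty\ge\tau|v|/8$ for all $v$. This follows from \eqref{eq:immersion} at interior points, and by continuity on the boundary. Choose $d$ rows of $M$ successively, each at Euclidean distance at least $c\tau$ from the span of its predecessors. This is possible by applying the inequality to a vector $v$ orthogonal to that span. The resulting matrix $M_0$ has bounded entries and $|\det M_0|\ge(c\tau)^d$, so $\|M_0^{-1}\|\le\tau^{-C}$.

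Let $\Phi_0$ consist of the chosen coordinates. Put $u=x'-x$ and $\Psi=M_0^{-1}(\Phi_0(x')-\Phi_0(x))$. By Taylor's theorem, $\Psi$ equals $u$, plus terms of degrees $2,\dots,\ell$ in $u$, plus a remainder $O(\tau^{-C}|u|^\alpha)$. As $|u|\le1$, for each multi-index $\iota$ of degree between $1$ and $\ell$ we get
\[
\Psi^\iota=u^\iota+\sum_{\deg\iota<\deg\iota'\le\ell}c_{\iota\iota'}u^{\iota'}+O(\tau^{-C}|u|^\alpha),\qquad|c_{\iota\iota'}|\le\tau^{-C}.
\]
This system has bounded size and is triangular with unit diagonal. Solving it expresses each $u^\iota$ as a combination of the $\Psi^{\iota'}$, with coefficients at most $\tau^{-C}$ and a remainder of the same form. Substitute these expressions into the Taylor expansion of $g$ at $x$, and use $|u|\le8\tau^{-1}\|\Phi(x')-\Phi(x)\|_\infty$.
\end{proof}

\end{document}
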